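\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,mathrsfs}

\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\Z{\mathbf{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\E{\mathsf{E}}
\newcommand\MM{\mathcal{M}}
\newcommand\NN{\mathcal{N}}
\newcommand\VV{\mathcal{V}}
\newcommand\rb{\mathscr{R}}
\newcommand\kernel{\mathsf{N}}
\newcommand\ud{\,\mathrm{d}}
\newcommand\dist{\operatorname{dist}}
\newcommand\ad{\operatorname{ad}}
\newcommand\diverg{\operatorname{div}}
\newcommand{\rn}[2]{\llbracket #1\rrbracket_{#2}}
\newcommand{\ave}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Kato's square root problem in all UMD spaces}
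\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $DB$ be a perturbed Dirac operator with bounded measurable coefficients. We prove that if $DB$ is bisectorial in the scalar space $L^p(\R^n;\C^N)$, then it has an $H^\infty$ functional calculus in $L^p(\R^n;X^N)$ for every UMD space $X$. No vector-valued resolvent bound is assumed. As a consequence, Kato's estimate $\|\sqrt Lu\|_p\eqsim\|\nabla u\|_p$ for complex elliptic operators holds for UMD-valued functions in the same open range of exponents as for scalar functions. Along the way we show that every UMD space has the RMF property, which answers a question of Hyt\"onen, McIntosh and Portal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of Burkholder, Bourgain and Figiel, a Calder\'on--Zygmund operator that is bounded on $L^p(\R^n)$ stays bounded on $L^p(\R^n;X)$ when $X$ is a UMD space; see \cite{HNVW}. The operators behind Kato's square root problem, solved in \cite{AHLMT} and recast in first order form in \cite{AKM,AAM}, are of a different kind. They need not have pointwise kernel bounds, and they are bounded only for a limited range of $p$ \cite{Au}. One might therefore expect them to extend only to a limited range of target spaces. This is what weighted extrapolation gives: it reaches $X=\ell^q$ for $q$ in the same interval as $p$ \cite{AM}.

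The purpose of this paper is to show that there is no such restriction. For perturbed Dirac operators, uniform resolvent bounds in the scalar space $L^p$ imply the $H^\infty$ calculus in $L^p(\R^n;X^N)$ for every UMD space $X$.

The vector-valued problem was first treated by Hyt\"onen, McIntosh and Portal \cite{HMP1}; see also \cite{HMP2}. They obtained the calculus under three hypotheses besides UMD. The resolvents have to be $R$-bounded in the \emph{$X$-valued} space, this has to hold for an open interval of exponents, and both $X$ and $X^*$ must have the RMF property. They asked whether UMD implies RMF, a property which also governs Carleson's embedding theorem \cite{HK}. For $X=\C$, Hyt\"onen and McIntosh \cite{HM} reduced the interval to a single exponent. Auscher and Stahlhut \cite{AS} then replaced $R$-bounds by uniform bounds, provided that $R$-bisectoriality is known at some exponent, and \cite{FMP} gives another scalar approach for accretive coefficients. For general UMD spaces, \cite{HNP} provides a calculus on Hardy spaces adapted to the operator, in place of Bochner spaces. We remove all three hypotheses of \cite{HMP1}. Even for $p=2$ and $X=\ell^q$ with $q$ far from $2$, the resulting Kato estimate appears to be new.

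There are three ingredients. First, UMD implies RMF. We prove this by chaining along the variation of a martingale, in the manner of Rademacher and Menshov (cf.\ \cite{LL}), using the variational inequality of Pisier and Xu \cite{PX}. Second, a parametrix reduces the $R$-boundedness of all resolvents to the boundedness of one operator, the perturbed Hodge projection. Third, and this is the main point, the Hodge projection extends to every UMD space. The reason is that the \emph{scalar} Kato theorem forces the operator to be weakly close to one with constant coefficients, at all locations and scales outside a Carleson set. On the good scales we can run a perturbation argument in $X$, and the remaining scales are so sparse that scalar bounds suffice.

The third step borrows several known methods. These are the div--curl argument of Murat and Tartar \cite{MT}, the compactness method of Avellaneda and Lin \cite{AL}, corona decompositions \cite{DS}, and sparse domination \cite{Le}. Our modified resolvents are inspired by the localized bases of numerical homogenization \cite{MP}.

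Section~\ref{sec:prelim} collects known facts. Section~\ref{sec:results} states the results and reduces them to three propositions. Section~\ref{sec:local} contains two lemmas on local operators, and Section~\ref{sec:rmf} treats the Rademacher maximal function. Section~\ref{sec:calculus} passes from the Hodge projection to quadratic estimates. The Hodge projection itself is handled in Sections~\ref{sec:carleson} and~\ref{sec:hodge}. An appendix completes the range of exponents for the square root.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the relevant quantities. We abbreviate $L^p=L^p(\R^n;\C^N)$ and $L^p(X)=L^p(\R^n;X^N)$, and denote an operator and its tensor extension by the same symbol. Dual pairings are sesquilinear. For a sequence $(x_k)$ in a Banach space $E$ and independent random signs $\varepsilon_k$, put
\[
 \rn{x_k}{E}:=\mathbb{E}\Big\|\sum_k\varepsilon_kx_k\Big\|_E ,
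\]
understood as a supremum over finite sums. If $E$ is a Lebesgue--Bochner space with exponent $p$, we write $\rn{u_k}{p}$. By Kahane's inequality this is comparable to the $L^p$ norm of $x\mapsto\rn{u_k(x)}{X}$. A set of operators is \emph{$R$-bounded} if $\rn{T_kx_k}{}\lesssim\rn{x_k}{}$ for all $T_k$ in the set.

Let $\mathcal S_\nu=\{z:|\arg(\pm z)|\le\nu\}\cup\{0\}$. A closed operator $T$ is \emph{($R$-)bisectorial with angle} $\omega<\pi/2$ if $\{(I+\lambda T)^{-1}:\lambda\notin\mathcal S_\nu\}$ is ($R$-)bounded for every $\nu\in(\omega,\pi/2)$. It has an \emph{$H^\infty$ calculus with angle} $\omega$ if it is bisectorial with angle $\omega$ and $\|f(T)\|\lesssim_\nu\|f\|_\infty$ for these $\nu$ and all bounded holomorphic $f$ on $\mathcal S_\nu$ with power decay at $0$ and $\infty$. In $L^p$ the calculus implies the quadratic estimate $\rn{2^ktT(I+4^kt^2T^2)^{-1}u}{p}\lesssim\|u\|_p$, uniformly in $t>0$.

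Let $\triangle_j$ be the set of dyadic cubes of side $2^j$. For $x\in Q\in\triangle_j$ and $\mu\in\Z^n$, let $\E_j^\mu u(x)$ be the average of $u$ on $Q+2^j\mu$. Put $\E_j=\E_j^0$ and $\mathscr P_j=(I-4^j\Delta)^{-1}$. Let $X$ be a UMD space and $1<p<\infty$. We freely use the contraction principle, the duality of randomized norms, the Mihlin multiplier theorem, and the $R$-boundedness of multipliers of uniformly bounded variation \cite[Section~2]{HMP1}. We also need \cite[Corollaries 4.5 and 5.6]{HMP1}, the first of which rests on a theorem of Figiel:
\begin{gather}
 \{\E_j^\mu\}_{j\in\Z}\text{ has $R$-bound }\lesssim\log(2+|\mu|)\text{ on }L^p(X),\label{eq:figiel}\\
 \rn{(\E_j-\mathscr P_j)u}{p}\lesssim\|u\|_p .\label{eq:EP}
\end{gather}

Numbers $\kappa_Q\ge0$ form a \emph{Carleson sequence} if $\sum_{Q\subseteq Q_0}\kappa_Q|Q|\lesssim|Q_0|$ for all dyadic $Q_0$. By the John--Nirenberg inequality, it suffices that $\|\sum_{Q\subseteq Q_0}\kappa_Q1_Q\|_q\lesssim|Q_0|^{1/q}$ for some $q>0$. A Carleson sequence satisfies $\sum_Q\kappa_Q|Q|\inf_QF\lesssim\int F$ for all $F\ge0$. We write $\MM$ for the Hardy--Littlewood maximal operator, and $\MM_sF=(\MM|F|^s)^{1/s}$.

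For $F\subseteq X$ let
\[
 \rb(F):=\sup\Big\{\rn{\lambda_kx_k}{X}:x_k\in F,\ \sum_k|\lambda_k|^2\le1\Big\}.
\]
Clearly $\rb(F+F')\le\rb(F)+\rb(F')$. If $X$ has finite cotype, as UMD spaces do, we may replace the signs by Gaussian variables, so up to a constant it suffices to consider distinct $x_k$. The Rademacher maximal function is $M_Ru(x)=\rb(\{\E_ju(x)\}_{j\in\Z})$. The space $X$ has \emph{RMF} if $M_R:L^2(\R^n;X)\to L^2(\R^n)$ is bounded. The following result is proved in Section~\ref{sec:rmf}.

\begin{theorem}\label{thm:rmf}
Every UMD space has RMF. More precisely, $\|M_Ru\|_p\lesssim\|u\|_p$ for all $1<p<\infty$.
\end{theorem}

\section{Statement of the results}\label{sec:results}

We use the framework of \cite{HMP2,HM}. Let $D=-i\sum_j\hat D_j\partial_j$ have constant $N\times N$ matrix coefficients. We assume that the spectra of the symbols $\hat D(\xi)$ lie in a fixed bisector of angle less than $\pi/2$, and that $|\hat D(\xi)e|\gtrsim|\xi||e|$ for $e$ in the range of $\hat D(\xi)$. Then $D^*$ has the same properties. By \cite[Section~4]{HMP2}, there are Fourier multipliers $\PP$ and $D^\dagger=\PP D^\dagger$, with symbols smooth away from $0$ and homogeneous of degrees $0$ and $-1$, such that $DD^\dagger=D^\dagger D=\PP$. The operator $\PP$ projects onto the closure of the range of $D$ along $\kernel(D)$.

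Let $B$ be a matrix function with $B,B^{-1}\in L^\infty$. We consider $DB$ on its maximal domain; it is similar to $BD$. The operators of \cite{HMP1} are
\[
 \Pi_B=\begin{pmatrix}0&A_1D_0^*A_2\\D_0&0\end{pmatrix},\qquad
 \Pi_{B^*}=\begin{pmatrix}0&D_0^*\\A_2D_0A_1&0\end{pmatrix},
\]
where $D_0D_0^*D_0=-\Delta D_0$ and $A_i,A_i^{-1}\in L^\infty$. Conjugation by $\operatorname{diag}(A_1,I)$ and $\operatorname{diag}(I,A_2)$, respectively, turns both into $DB$ with $D=\left(\begin{smallmatrix}0&D_0^*\\D_0&0\end{smallmatrix}\right)$ and $B=\operatorname{diag}(A_1,A_2)$. Hence the next theorem contains \cite[Theorem~3.1]{HMP1}.

\begin{theorem}\label{thm:main}
Let $X\neq\{0\}$ be a UMD space, $1<p<\infty$ and $0\le\omega<\pi/2$. The following are equivalent:
\begin{enumerate}
\item $DB$ is bisectorial with angle $\omega$ in $L^p(\R^n;\C^N)$.
\item $DB$ is bisectorial with angle $\omega$ in $L^p(\R^n;X^N)$.
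\item $DB$ is $R$-bisectorial with angle $\omega$ in $L^p(\R^n;X^N)$.
\item $DB$ has an $H^\infty$ calculus with angle $\omega$ in $L^p(\R^n;X^N)$.
\end{enumerate}
\end{theorem}

Condition (1) does not involve $X$, and it holds for $p=2$ if $D$ is self-adjoint and $B$ is accretive \cite{AAM}. The UMD assumption cannot be weakened. Indeed, $-i\,\mathrm d/\mathrm dx$ is bisectorial in $L^p(\R;X)$ for every Banach space $X$, and its sign is a multiple of the Hilbert transform.

Now let $L=-\diverg A\nabla$, where $A$ is a bounded complex matrix function with $\operatorname{Re}\ave{A(x)\xi,\xi}\gtrsim|\xi|^2$. Let $p_-(L)<2<q_+(L)$ be the critical exponents of \cite{Au}. The interval between them is the interior of the set of $p$ for which the scalar operator $\nabla L^{-1/2}$ is bounded on $L^p$.

\begin{corollary}\label{cor:kato}
For every UMD space $X$ and all $p\in(p_-(L),q_+(L))$,
\[
 \|\sqrt Lu\|_{L^p(\R^n;X)}\eqsim\|\nabla u\|_{L^p(\R^n;X^n)},\qquad u\in C_c^\infty(\R^n)\otimes X .
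\]
If $q_+(L^*)'<p<q_+(L)$, and in particular if $p=2$, then $L$ also has an $H^\infty$ calculus in $L^p(\R^n;X)$.
\end{corollary}

\begin{proof}
Take $D_0=\nabla$, $A_1=I$ and $A_2=A$. By \cite[Section~6]{AS}, condition (1) holds for $q_+(L^*)'<p<q_+(L)$, so $\Pi_B$ has an $H^\infty$ calculus in $L^p(X)$. The first diagonal entry of $\Pi_B^2$ is $L$, which gives the calculus of $L$. The bounded involution $\operatorname{sgn}(\Pi_B)$ maps $(0,\nabla u)$ to $(\sqrt Lu,0)$, which gives the estimate. The remaining exponents lie in $(p_-(L),2)$ and are treated in Appendix~\ref{app}.
\end{proof}

\begin{remark}
As in \cite{HMP1}, we assume that $B$ is invertible. We do not treat coefficients that are coercive only on the range of $D$, as the scalar results of \cite{HM,AS} do. Our constants come from a compactness argument and are not explicit.
\end{remark}

We next reduce Theorem~\ref{thm:main} to three propositions. \emph{From now on we assume} (1). Put $Y=\PP L^p$ and
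\[
 R_\lambda=(I+\lambda DB)^{-1},\qquad P_t=R_{it}R_{-it},\qquad Q_t=tDBP_t=\tfrac i2(R_{it}-R_{-it}).
\]
The adjoint $D^*B^*$ of $BD$ satisfies (1) in $L^{p'}$, so all that we prove also applies to $(D^*,B^*,p',X^*)$.

Bisectoriality in a reflexive space gives $L^p=\kernel(DB)\oplus Y$, that is, $L^p=\kernel(D)\oplus BY$. Hence $\PP B$ is invertible on $Y$, and we define
\[
 K:=(\PP B|_Y)^{-1}\PP .
\]
Thus $y=Kf$ is the unique $y\in Y$ with $By-f\in\kernel(D)$, and $KB$ is the Hodge projection onto $Y$ along $\kernel(DB)$.

\begin{proposition}\label{prop:hodge}
For every UMD space $X$, the operator $K$ extends boundedly to $L^p(X)$.
\end{proposition}

\begin{proposition}\label{prop:R}
Let $X\ne\{0\}$ be a UMD space and $1<r<\infty$. If $K$ extends boundedly from $(L^p\cap L^r)\otimes X$ to $L^r(X)$, then $DB$ is $R$-bisectorial with angle $\omega$ in $L^r(X)$, and its resolvents extend those in $L^p$.
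\end{proposition}

\begin{proposition}\label{prop:quad}
If $X$ is a UMD space and $DB$ is $R$-bisectorial in $L^p(X)$, then $\rn{Q_{\tau2^k}u}{p}\lesssim\|u\|_p$ for $u\in L^p(X)$ and $1\le\tau\le2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each of (3) and (4) implies (2), and (2) implies (1) by restriction to a one-dimensional subspace of $X$. Propositions~\ref{prop:hodge} and~\ref{prop:R} show that (1) implies (3).

To obtain (4), let $\psi_t(z)=tz/(1+t^2z^2)$. For $f$ as in the definition of the calculus and a numerical constant $c$,
\[
 f(DB)=c\int_0^\infty Q_t\,(f\psi_t^2)(DB)\,Q_t\,\frac{\ud t}t .
\]
By (3) and the Cauchy integral, the middle factors have $R$-bound $\lesssim\|f\|_\infty$. Therefore
\[
 |\ave{f(DB)u,v}|\lesssim\|f\|_\infty\sup_{1\le\tau\le2}\rn{Q_{\tau2^k}u}{p}\,\rn{Q^*_{\tau2^k}v}{p'} .
\]
Now apply Proposition~\ref{prop:quad} to $DB$ and to $D^*B^*$, which is similar to $(DB)^*$.
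\end{proof}

We shall use the scalar form of Kato's theorem, as stated in \cite[Theorem~2.5]{HM} and \cite[Theorem~4.7]{AS}:
\begin{equation}\label{eq:scalar}
 \text{if $DB$ is $R$-bisectorial in $L^r$, then it has an $H^\infty$ calculus in $L^r$.}
\end{equation}
The operator $\PP B\PP+I-\PP$ is bounded on every $L^r$ and invertible on $L^p$. By \v Sne\u\i berg's theorem it is invertible on $L^r$ for $r$ near $p$, with consistent inverses \cite[Theorem~8.1]{KMM}; this use of the theorem follows \cite{HM,AS}. So $K$ is bounded on these $L^r$. Proposition~\ref{prop:R} with $X=\C$, whose proof uses only Lemma~\ref{lem:kernel}, and \eqref{eq:scalar} now give the following.
\begin{equation}\label{eq:near}
 \parbox{0.85\textwidth}{For $r$ near $p$, the operators $DB$ in $L^r$ and $D^*B^*$ in $L^{r'}$ are $R$-bisectorial, have an $H^\infty$ calculus, and have resolvents independent of $r$.}
\end{equation}

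\section{Local operators}\label{sec:local}

Write $\ad_\eta U=\eta U-U\eta$. We call a family $(U_j)$ of operators on $L^r$ \emph{local} if
\[
 \|\ad_\eta^MU_j\|\lesssim_M(2^j\|\nabla\eta\|_\infty)^M
\]
for all $M\ge0$ and all bounded real Lipschitz functions $\eta$. If $\eta=1$ on $E$ and $\eta=0$ on $F$, then $1_EU1_F=1_E(\ad^M_\eta U)1_F$. Hence
\begin{equation}\label{eq:off}
 \|1_EU_j1_F\|\lesssim_M(1+2^{-j}\dist(E,F))^{-M}.
\end{equation}
In particular, $U_j$ maps bounded functions to functions that are uniformly locally in $L^r$. We write $U_j1$ for the matrix function obtained by applying $U_j$ to constant vectors.

By Leibniz' rule, sums, products, adjoints and uniformly bounded inverses of local families are local. So are multiplications by uniformly bounded functions, and convolutions with the dilates $\theta_j=2^{-jn}\theta(2^{-j}\cdot)$ of an integrable, rapidly decaying function $\theta$. Bounded families of resolvents $R_\lambda$ with $|\lambda|\eqsim2^j$ are local, because $\ad_\eta R_\lambda=\lambda R_\lambda[D,\eta]BR_\lambda$ and thus
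\begin{equation}\label{eq:ad}
 \ad_\eta^MR_\lambda=M!\,(\lambda R_\lambda[D,\eta]B)^MR_\lambda .
\end{equation}

Fix $\varphi$ with $\hat\varphi$ real, smooth, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put
\[
 S_ju=\varphi_j*u,\qquad V_j=2^{-j}(I-S_j)D^\dagger .
\]
Then $S_iS_j=S_j$ for $i<j$, and $2^jDV_j=(I-S_j)\PP$. The symbol of $V_j$ is $v(2^j\xi)$, where $|\partial^\alpha v(\xi)|\lesssim(1+|\xi|)^{-1-|\alpha|}$. So $(V_j)$ is local, and it is $R$-bounded on $L^r(X)$ for every UMD space $X$.

Given a $1$-Lipschitz function $d\ge0$, we use the weights
\[
 w_j:=(1+2^{-j}d)^{-n-1}.
\]
They increase with $j$ and satisfy $w_j(x)\le(1+2^{-j}|x-y|)^{n+1}w_j(y)$. The choice $d=0$ gives $w_j=1$.

\begin{lemma}\label{lem:kernel}
Let $X$ be a UMD space and $1<s<\infty$. Consider operators $U_j$, possibly several for each $j$, whose matrix kernels are measurable in $x$ and satisfy
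\[
 |\partial_y^\alpha k_j(x,y)|\le C\,2^{-j(n+|\alpha|)}(1+2^{-j}|x-y|)^{-2n-2},\qquad|\alpha|\le n+1 .
\]
Then the operators $w_jU_jw_j^{-1}$ have $R$-bound $\lesssim C$ on $L^s(X)$, independently of $d$.
\end{lemma}

\begin{proof}
Let $x\in Q\in\triangle_j$. Multiply $k_j(x,\cdot)$ by a smooth cutoff which equals $1$ on $Q+2^j\mu$, and expand in a Fourier series on the doubled cube. This gives
\[
 U_j=\sum_{\mu,\nu\in\Z^n}c_{j,\mu,\nu}\,\E_j^\mu\,e_{j,\nu},\qquad
 |c_{j,\mu,\nu}(x)|\lesssim C(1+|\mu|)^{-2n-2}(1+|\nu|)^{-n-1},
\]
where $e_{j,\nu}(y)=\exp(i\pi2^{-j}\nu\cdot y)$. By the contraction principle we may replace $w_j$ by $\E_jw_j$. This function passes through $\E_j^\mu$ at the cost of a multiplier of size $\lesssim(1+|\mu|)^{n+1}$. Apply \eqref{eq:figiel} and sum over $\mu$ and $\nu$.
\end{proof}

The lemma applies to convolutions with dilates of a Schwartz function. By \eqref{eq:off}, it also applies to $S_{j-a}U_jS_{j-b}$ whenever $(U_j)$ is local in \emph{some} scalar space $L^r$, with a constant depending on $a$ and $b$. This is how scalar information enters the vector-valued estimates.

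For the next lemma, let
\[
 \ave{g}_{k,x}:=\int|g(y)|\,2^{-kn}(1+2^{-k}|x-y|)^{-2n-1}\ud y .
\]

\begin{lemma}\label{lem:carleson}
Let $(U_k)$ be local in $L^r$. Suppose that $\rn{1_{k\le J}U_kf}{r}\lesssim\|f\|_r+2^J\|\nabla f\|_r$ for all $J\in\Z$ and $f\in C_c^\infty$. Then
\begin{equation}\label{eq:car}
 \Big\|\Big(\sum_{k\le J}|U_k1|^2\Big)^{1/2}\Big\|_{L^r(Q)}\lesssim|Q|^{1/r},\qquad Q\in\triangle_J,
\end{equation}
and the numbers $\sup_{x\in3Q}\ave{U_k1}_{k,x}^2$, $Q\in\triangle_k$, form a Carleson sequence.
\end{lemma}

\begin{proof}
Let $f$ be a cutoff adapted to $Q$ with $f=1$ on $3Q$. By \eqref{eq:off}, $\|U_k(1-f)\|_{L^r(Q)}\lesssim2^{k-J}|Q|^{1/r}$, and \eqref{eq:car} follows. Let $g_Q$ be the average of $|U_k1|$ on $Q\in\triangle_k$. Stein's inequality, which is \eqref{eq:figiel} with $\mu=0$, and the John--Nirenberg inequality show that $(g_Q^2)$ is a Carleson sequence. For $x\in3Q$,
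\[
 \ave{U_k1}^2_{k,x}\lesssim\sum_\mu(1+|\mu|)^{-2n-1}g^2_{Q+2^k\mu}.
\]
The shift by $\mu$ multiplies the Carleson constant by at most $C(1+|\mu|)^n$, so the series converges.
\end{proof}

\section{The Rademacher maximal function}\label{sec:rmf}

We begin with an elementary inequality. For vectors $x_i$ in any Banach space,
\begin{equation}\label{eq:elem}
 \sup_{\|\lambda\|_{\ell^2}\le1}\rn{\lambda_ix_i}{X}\lesssim\big(\sup_i\|x_i\|\big)^{1/2}\rn{x_i}{X}^{1/2}.
\end{equation}
Indeed, the terms with $|\lambda_i|\le\delta$ contribute $\lesssim\delta\rn{x_i}{X}$ by the contraction principle. The other $\lambda_i$ have $\ell^1$ norm at most $\delta^{-1}$, so they contribute at most $\delta^{-1}\sup_i\|x_i\|$. Now optimize in $\delta$.

\begin{proof}[Proof of Theorem~\ref{thm:rmf}]
Let $f_1,\dots,f_L$ be an $X$-valued martingale, and put $f_0=0$. A UMD space has finite martingale cotype. Hence, by the theorem of Pisier and Xu \cite{PX}, there is a $q<\infty$ such that the functions
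\[
 v_k:=\sup_{0\le k_0<k_1<\dots\le k}\sum_i\|f_{k_i}-f_{k_{i-1}}\|^q
\]
satisfy $\|v_L^{1/q}\|_p\lesssim\|f_L\|_p$ for $1<p<\infty$. They are adapted, $v_0=0$, and $\|f_l-f_k\|^q\le v_l-v_k$ for $k\le l$.

For $m\ge0$, let $J_m$ consist of $0$ and all $k\ge1$ with $\lfloor2^mv_k\rfloor>\lfloor2^mv_{k-1}\rfloor$. Then $J_{m-1}\subseteq J_m$. The successive elements $\sigma_i$ of $J_m$, continued by the value $L$, are stopping times. Let $d_i^m=f_{\sigma_i}-f_{\sigma_{i-1}}$ and $s_m=\rn{(d_i^m)_i}{X}$. The UMD property, applied to the martingale $(f_{\sigma_i})_i$, gives $\|s_m\|_p\lesssim\|f_L\|_p$ uniformly in $m$.

Fix a point where $v_L<1$, and let $\pi_m(k)$ be the largest element of $J_m$ not exceeding $k$. Then $\pi_0(k)=0$ and $v_k-v_{\pi_m(k)}<2^{-m}$. Consequently
\[
 f_k=\sum_{m\ge1}\big(f_{\pi_m(k)}-f_{\pi_{m-1}(k)}\big),
\]
and the $m$th term has norm at most $2^{(1-m)/q}$. Between $\pi_{m-1}(k)$ and $k$, the integer $\lfloor2^{m-1}v\rfloor$ is constant, so $\lfloor2^mv\rfloor$ increases at most once. The $m$th term is therefore either zero or one of the $d_i^m$. Applying \eqref{eq:elem} to those $d_i^m$ whose norm is at most $2^{(1-m)/q}$, we get
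\[
 \rb(\{f_k\}_k)\le CF,\qquad F:=\sum_{m\ge1}2^{-m/(2q)}s_m^{1/2}.
\]
Since $\|F\|_{2p}\lesssim\|f_L\|_p^{1/2}$, it follows that
\[
 |\{\rb(\{f_k\}_k)>C\}|\le|\{v_L\ge1\}|+|\{F>1\}|\lesssim\|f_L\|_p^p .
\]
By homogeneity this is a weak type $(p,p)$ estimate, valid for every $p\in(1,\infty)$. Marcinkiewicz interpolation and monotone convergence finish the proof.
\end{proof}

We also need a version for smooth partial sums. Fix an even function $\theta\in C_c^\infty$, supported in the unit ball, with $\hat\theta(\xi)\ne0$ for $|\xi|\le2$. Put $\psi=\Delta\theta$.

\begin{corollary}\label{cor:rmf}
Let $X$ be a UMD space, $1<s<\infty$, and let $(z_i)$ be a finite sequence in $L^s(X)$. Then $Z_k=\sum_{i\ge k}\psi_i*z_i$ satisfies $\|\rb(\{Z_k(\cdot)\}_k)\|_s\lesssim\rn{z_i}{s}$.
\end{corollary}

\begin{proof}
Let $Z=\sum_i\psi_i*z_i$. The multiplier theorem and duality give $\|Z\|_s\lesssim\rn{z_i}{s}$. Moreover,
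\[
 Z_k-\mathscr P_kZ=-\sum_{i\ge k}4^{k-i}\mathscr P_k\big((\Delta\psi)_i*z_i\big)+\sum_{i<k}4^{i-k}(I-\mathscr P_k)(\theta_i*z_i).
\]
All the operators here are $R$-bounded, so summing over $i-k$ gives $\rn{Z_k-\mathscr P_kZ}{s}\lesssim\rn{z_i}{s}$. Finally,
\[
 \rb(\{Z_k(x)\}_k)\lesssim M_RZ(x)+\rn{Z_k(x)-\E_kZ(x)}{X},
\]
and we conclude by Theorem~\ref{thm:rmf} and \eqref{eq:EP}.
\end{proof}

\section{From the Hodge projection to quadratic estimates}\label{sec:calculus}

We shall repeatedly use the identity
\begin{equation}\label{eq:RD}
 R_\lambda\,\lambda D=(I-R_\lambda)B^{-1}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:R}]
Let $\nu>\omega$ and $\lambda\notin\mathcal S_\nu$. On $L^p$, put $G=\PP BR_\lambda\PP$. The resolvent preserves $Y$ and is the identity on $\kernel(DB)$. Hence $KG=R_\lambda\PP$ and
\begin{equation}\label{eq:RG}
 R_\lambda=I-KB+KGKB .
\end{equation}
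Since $B^{-1}-K$ maps into $\kernel(DB)$, we also have $GK=\PP BR_\lambda B^{-1}$. Together with \eqref{eq:RD}, this gives
\[
 \lambda DG=\PP-KG,\qquad G\lambda D=\PP-GK .
\]
Let $\delta>0$ be small, choose $j$ with $\delta|\lambda|\le2^j<2\delta|\lambda|$, and put $S=S_j$ and $W=2^j\lambda^{-1}V_j$. Then $(I-S)\PP=W\lambda D=\lambda DW$, so
\[
 G=SG+W-WKG,\qquad G=GS+W-GKW .
\]
Combining these two identities, we find
\begin{equation}\label{eq:parametrix}
 (I+WK)\,G\,(I+KW)=W+WKW+SW+\PP(SBR_\lambda S)\PP .
\end{equation}
The family of all $W$ has $R$-bound $\lesssim\delta$ on $L^p$, $L^r$ and $L^r(X)$, and $K$ is bounded on these three spaces. For small $\delta$, the outer factors on the left are thus inverted by Neumann series, which are $R$-bounded and consistent on the three spaces. The right side is $R$-bounded on $L^r(X)$ by Lemma~\ref{lem:kernel}. So the operators $G$, and by \eqref{eq:RG} the operators $R_\lambda$, extend from $(L^p\cap L^r)\otimes X$ to an $R$-bounded family on $L^r(X)$.

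The extension of $R_\lambda$ is a right inverse of $I+\lambda DB$ because this operator is closed. It is a left inverse because $B^{-1}(C_c^\infty\otimes X)$ is a core.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quad}]
With RMF available, we can follow \cite{HMP1}. Put $U_k=Q_{\tau2^k}$. Since $U_k$ vanishes on $\kernel(DB)$, it suffices to consider $y\in\PP L^p(X)$. The quadratic $T(1)$ theorem \cite[Theorem~6.1]{HMP1} states that
\[
 \rn{(U_k-(U_k1)\E_k)y}{p}\lesssim\|y\|_p ,
\]
provided that $(U_k)$ is $R$-bounded and the following two conditions hold.

First, for every $M$, the operators $1_EU_k1_F$ with $\dist(E,F)>\varrho2^k$ must have $R$-bound $\lesssim_M(1+\varrho)^{-M}$. This follows from \eqref{eq:ad}, in the same way as \eqref{eq:off}.

Second, we need $\rn{U_k(I-\mathscr P_k)y}{p}\lesssim\|y\|_p$. With $t=\tau2^k$,
\[
 U_k(I-\mathscr P_k)y=(I-P_t)B^{-1}\,t^{-1}D^\dagger(I-\mathscr P_k)y .
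\]
Here $(I-P_t)B^{-1}$ is $R$-bounded, and $\rn{2^{-k}D^\dagger(I-\mathscr P_k)y}{p}\lesssim\|y\|_p$ by the multiplier theorem.

It remains to estimate the principal part. By \eqref{eq:near} and Lemma~\ref{lem:carleson}, the bound \eqref{eq:car} holds for some $r>p$. Carleson's inequality \cite[Theorem~8.2]{HMP1} states that this implies $\rn{(U_k1)\E_ky}{p}\lesssim\|y\|_p$ when $X$ has RMF. Theorem~\ref{thm:rmf} supplies this hypothesis.
\end{proof}

\section{Carleson measure estimates}\label{sec:carleson}

This section is purely scalar. For a small $\delta>0$, put $t_j=2^j/\delta$ and
\[
 \Lambda_j:=I-(I-S_j)\PP=I-2^jDV_j,\qquad T_j:=\Lambda_j+it_jDB .
\]
By \eqref{eq:RD},
\[
 T_j=(I+it_jDB)\big(I+i\delta(I-R_{it_j})B^{-1}V_j\big).
\]
In view of \eqref{eq:near}, we can fix $\delta$ so small that $T_j^{-1}$ and $T_j^{-1}t_jD$ are local and $R$-bounded in $L^r$ for $r$ near $p$. We arrange the same for the pair $(D^*,B^*)$. Note that $\Lambda_j=S_j$ on $Y$, and that $T_j^{-1}a-a\in Y$ for all $a\in L^p$.

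For an integer $m\ge2$, let
\[
 H_k:=2^{k-m}\nabla S_{k-m}T_k^{-1}S_{k-1},\qquad
 \beta_k(x):=\int|h_k(x,y)|(1+2^{-k}|x-y|)^{2n+3}\ud y ,
\]
where $h_k$ is the kernel of $H_k$. Thus $\beta_k$ measures how much a solution at scale $2^k$ oscillates at scale $2^{k-m}$. From \eqref{eq:off} we get
\begin{equation}\label{eq:crude}
 |h_k(x,y)|\lesssim_M2^{mn}2^{-kn}(1+2^{-k}|x-y|)^{-M},\qquad\text{so}\quad\beta_k\lesssim2^{mn},
\end{equation}
with constants independent of $m$. For constant $B$ one has $\beta_k\lesssim2^{-m}$ and $H_k1=0$. We show that the general case differs from this only by a Carleson error.

\begin{proposition}\label{prop:good}
There is a constant $C_0$ with the following property. For each $m\ge2$, put
\[
 \kappa_k(x):=|H_k1(x)|^2+1_{\{\beta_k>C_02^{-m}\}}(x),\qquad
 \kappa_Q:=\sup_{x\in3Q}\kappa_k(x)\quad(Q\in\triangle_k).
\]
Then $(\kappa_Q)$ is a Carleson sequence, with a constant depending on $m$.
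\end{proposition}

\begin{proof}
\emph{Step 1: the term $H_k1$.} Write $t=t_k$. From $P_t=I-tDBQ_t$ and $tDBP_t=Q_t$, we obtain $T_kP_t=\Lambda_k+(i-tDS_kB)Q_t$. Hence
\[
 T_k^{-1}\Lambda_kf=f-tDBQ_tf-T_k^{-1}(i-tDS_kB)Q_tf .
\]
Apply $2^{k-m}\nabla S_{k-m}$, and use $\|\Lambda_kf-S_{k-1}f\|_p\lesssim2^k\|\nabla f\|_p$. This shows that $H_kf$ is the sum of an $R$-bounded family applied to $Q_{t_k}f$ and an error of norm $\lesssim2^k\|\nabla f\|_p$. By \eqref{eq:near}, Lemma~\ref{lem:carleson} applies to $(H_k)$. Since $H_k1=S_{k-m-1}H_k1$, we have $|H_k1(x)|\lesssim_m\ave{H_k1}_{k,x}$. This takes care of the first term of $\kappa_k$.

\emph{Step 2: a quadratic estimate for the flux.} We claim that
\begin{equation}\label{eq:flux}
 \rn{t_k\nabla(I-t_k^2\Delta)^{-1}BP_{t_k}f}{p}\lesssim\|f\|_p .
\end{equation}
Let $\Pi=\left(\begin{smallmatrix}0&-\diverg\\\nabla&0\end{smallmatrix}\right)$ act on $\C^N\oplus\C^{nN}$, and let $\iota$ be the inclusion of the first summand. Consider
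\[
 D'=\begin{pmatrix}D&0\\0&\Pi\end{pmatrix},\qquad B'=\begin{pmatrix}B&0\\\iota B&I\end{pmatrix}.
\]
This pair satisfies the assumptions of Section~\ref{sec:results}. The resolvent $(I+itD'B')^{-1}$ is triangular. Its diagonal entries are $R_{it}$ and $R^0_{it}:=(I+it\Pi)^{-1}$, and its lower left entry is $(R_{it}^0-I)\iota BR_{it}$. So $D'B'$ is $R$-bisectorial in the scalar $L^p$ space, and by \eqref{eq:scalar} it satisfies quadratic estimates.

Let $P_t^0$ and $Q_t^0$ be the operators associated with $\Pi$. The lower left entry of $tD'B'(I+t^2(D'B')^2)^{-1}$ is $Q_t^0\iota BP_t+(P_t^0-I)\iota BQ_t$. Its $\C^{nN}$-component is $t\nabla(I-t^2\Delta)^{-1}BP_t$. This proves \eqref{eq:flux}.

Now pass to the pair $(D^*,B^*)$, whose operators we mark with a tilde. With $t=t_k$, define the matrix functions
\[
 \chi_k=\tilde P_t1,\qquad\gamma_k=\tilde Q_t1,\qquad q_k=B^*\chi_k .
\]
In the sense of distributions,
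\begin{equation}\label{eq:corrector}
 \chi_k=I-tD^*B^*\gamma_k,\qquad tD^*q_k=\gamma_k .
\end{equation}
Put
\[
 \rho_k(x):=\ave{\gamma_k}_{k,x}+\ave{t\nabla(I-t^2\Delta)^{-1}q_k}_{k,x}.
\]
By \eqref{eq:near}, \eqref{eq:flux} and Lemma~\ref{lem:carleson}, the numbers $\sup_{3Q}\rho_k^2$ form a Carleson sequence. It remains to find $C_0$, and for each $m$ an $\epsilon_m>0$, such that
\begin{equation}\label{eq:compact}
 \rho_k(x)<\epsilon_m\quad\Longrightarrow\quad\beta_k(x)\le C_02^{-m}.
\end{equation}

\emph{Step 3: compactness.} Fix $m$, and take any sequence $(k_\nu,x_\nu)$ along which $\rho_{k_\nu}(x_\nu)\to0$. We show that a subsequence of $\beta_{k_\nu}(x_\nu)$ has a limit at most $C2^{-m}$, where $C$ depends neither on $m$ nor on the sequence. Then \eqref{eq:compact} follows with $C_0=2C$.

Replace $B$ by $B_\nu=B(x_\nu+2^{k_\nu}\cdot)$. This moves the point to $(0,0)$ and preserves all operator bounds. We now use the subscript $\nu$ for the objects at scale $0$ that belong to $B_\nu$, and write $t=t_0$.

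The functions $\gamma_\nu$ and $q_\nu$ are uniformly locally bounded in $L^{r'}$ for some $r'>p'$. As $\gamma_\nu\to0$ in $L^1_{\rm loc}$, we get $\gamma_\nu\to0$ in $L^{p'}_{\rm loc}$. Along a subsequence, $q_\nu\to q$ weakly in $L^{p'}_{\rm loc}$, and $\nabla(I-t^2\Delta)^{-1}q=0$. So $q$ is a constant matrix, bounded independently of the sequence. Put $B_\infty=q^*$.

Let $a$ be a Schwartz function and $u_\nu=T_\nu^{-1}a$. Along a further subsequence, $u_\nu\to u$ and $B_\nu u_\nu\to v$ weakly in $L^p$. We claim that $v=B_\infty u$. The equation shows that $DB_\nu u_\nu$ is bounded in $L^p$, and that
\[
 u_\nu=a+Dz_\nu,\qquad z_\nu=\PP(V_0u_\nu-itB_\nu u_\nu).
\]
Since $\nabla z_\nu=\nabla D^\dagger Dz_\nu$, the sequence $z_\nu$ is bounded in $W^{1,p}$. We may thus assume that $z_\nu\to z$ in $L^p_{\rm loc}$, with $u=a+Dz$.

For $\zeta\in C_c^\infty(\R^n;\R)$ and $e\in\C^N$, we evaluate $I_\nu=\int\zeta\ave{B_\nu u_\nu,\chi_\nu e}$ in two ways. The first identity in \eqref{eq:corrector} gives
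\[
 I_\nu=\int\zeta\ave{B_\nu u_\nu,e}-t\int\ave{D(\zeta B_\nu u_\nu),B_\nu^*\gamma_\nu e}\longrightarrow\int\zeta\ave{v,e}.
\]
By the second, $D^*(\zeta q_\nu e)$ is bounded in $L^{p'}$, so it tends weakly to $D^*(\zeta qe)$. Hence
\[
 I_\nu=\int\zeta\ave{a,q_\nu e}+\int\ave{z_\nu,D^*(\zeta q_\nu e)}\longrightarrow\int\zeta\ave{u,qe}.
\]
This proves the claim.

Let $T_\infty=\Lambda_0+itDB_\infty$, a Fourier multiplier with smooth symbol. We have shown that for each Schwartz function $a$ there is a $u$ with $T_\infty u=a$ and $\|u\|_p\lesssim\|a\|_p$. By duality, $\|g\|_{p'}\lesssim\|T_\infty^*g\|_{p'}$ for Schwartz functions $g$. Test this with $g(x)=\varphi(\epsilon x)e^{i\xi\cdot x}e$ and let $\epsilon\to0$. It follows that the square matrices $\hat T_\infty(\xi)$ have uniformly bounded inverses.

Thus $u=T_\infty^{-1}a$ is unique, and $T_\nu^{-1}a\to T_\infty^{-1}a$ weakly along the first subsequence. The kernel $\Psi$ of $T_\infty^{-1}S_{-1}$ is a Schwartz function, with seminorms bounded independently of $m$ and of the sequence. Since $S_{-m}S_{-1}=S_{-1}$, we obtain $h_\nu(0,y)\to2^{-m}\nabla\Psi(-y)$ for every $y$. By \eqref{eq:crude} and dominated convergence,
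\[
 \beta_\nu(0)\longrightarrow2^{-m}\int|\nabla\Psi(y)|(1+|y|)^{2n+3}\ud y\le C2^{-m}.\qedhere
\]
\end{proof}

\section{Extension of the Hodge projection}\label{sec:hodge}

Let $X$ be a UMD space. For $y\in Y\otimes X$, put
\[
 y_j:=y-T_j^{-1}S_jy=i(T_j^{-1}t_jD)By\ \in Y\otimes X .
\]
Since $S_Jy\to0$, we have $y_J\to y$ in $L^p(X)$ as $J\to\infty$. The function $z=T_J^{-1}S_Jy=y-y_J$ satisfies $it_JDBz=S_Jy_J$. Hence $T_kz=S_kz+2^{k-J}S_Jy_J$, and therefore
\begin{equation}\label{eq:cocycle}
 y_J-y_k=T_k^{-1}\big(S_ky_J-2^{k-J}S_Jy_J\big),\qquad k\le J .
\end{equation}
Proposition~\ref{prop:hodge} will follow from two applications of the next estimate.

\begin{proposition}\label{prop:apriori}
There is an $m\ge2$ such that $\|y\|_p\lesssim\rn{S_{j-m}y_j}{p}$ for all $y\in Y\otimes X$.
\end{proposition}

Put $g_j=S_{j-m}y_j$ and $G(x)=\rn{g_j(x)}{X}$. We may assume that $G\in L^p(\R^n)$. Fix $s\in(1,p)$, and fix $r>p$ close to $p$. We first treat a region in which the coefficients $\kappa_k$ of Proposition~\ref{prop:good} are small.

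\begin{lemma}\label{lem:tree}
The following holds if $m$ is large enough, independently of $y$. Let $Q_0\in\triangle_J$, and let $d\ge\dist(\cdot,Q_0)$ be a $1$-Lipschitz function such that
\begin{equation}\label{eq:small}
 \sum_{k\le J:\ 2^k>d(x)}\kappa_k(x)\le4^{-m}\qquad\text{for all }x\in\R^n .
\end{equation}
Then $\NN:=\sup_{j\le J}w_j\|S_jy_J\|_X$ satisfies $\|\NN\|_s\lesssim\|w_JG\|_s$.
\end{lemma}

\begin{proof}
Put $a_j=S_jy_J$ and $e_j=2^j\nabla a_j$. Fix $j_0<J-m$, and let $\VV=\rn{1_{j_0\le j\le J}\,w_je_j}{s}$. This is finite, because $e_j\in L^p$ and $w_j\in L^1\cap L^\infty$. In this proof, constants are independent of $m$ unless indicated.

\emph{Step 1: the averages are controlled by their gradients.} Let $c_k$, $j_0<k\le J$, be measurable matrix functions with $|c_k|\le1$ and $\sum_{k:2^k>d(x)}|c_k(x)|^2\le1$. We claim that
\begin{equation}\label{eq:slope}
 \rn{c_kw_ka_k}{s}\lesssim\VV+\|w_Ja_J\|_s .
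\end{equation}
We may assume that the $c_k$ are scalar. Let $\psi$ be as in Corollary~\ref{cor:rmf}, and let $j_0<i<J$. The symbol of $S_i-S_{i+1}$ is supported where $1/2\le2^i|\xi|\le2$. There $\hat\psi(2^i\xi)\ne0$, and the symbol of $S_{i-1}$ equals $1$. So $a_i-a_{i+1}=\psi_i*z_i$, where $z_i$ is the convolution of $e_{i-1}$ with the $2^i$-dilate of a fixed Schwartz function. Lemma~\ref{lem:kernel} gives
\[
 \rn{w_iz_i}{s}+\rn{w_i(a_i-a_{i+1})}{s}\lesssim\VV .
\]
Let $z_i'=1_{\{d<2^{i+1}\}}z_i$ and $Z_k=\sum_{k\le i<J}\psi_i*z_i'$. Then $\rn{z_i'}{s}\lesssim\VV$.

Given $x$ and $k$, let $k^*$ be the least $i\ge k$ such that $2^i>d(x)$ or $i=J$. If $2^i>d(x)$, then $z_i=z_i'$ on the ball of radius $2^i$ about $x$. Therefore
\[
 a_k(x)=a_J(x)+Z_{k^*}(x)+\sum_{k\le i<k^*}(a_i-a_{i+1})(x).
\]
The weights $w_k(x)$ decay geometrically as $2^k$ decreases below $d(x)$, so $\sum_k|c_kw_k|^2\lesssim w_J^2\le1$. Thus the first term contributes $\lesssim\|w_Ja_J\|_s$ to \eqref{eq:slope}. The second contributes $\lesssim\|\rb(\{Z_k(\cdot)\}_k)\|_s\lesssim\VV$, by Corollary~\ref{cor:rmf}.

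In the last sum we have $2^i\le d(x)$, and so $w_k(x)\lesssim2^{k-i}w_i(x)$. For fixed $l=i-k$, the contraction principle bounds its contribution by $C2^{-l}\VV$. Summing over $l\ge0$ proves \eqref{eq:slope}.

\emph{Step 2: the gradients.} For $J-m<j\le J$ we have $a_j=S_jg_J$. By Lemma~\ref{lem:kernel}, these terms of $\VV$, as well as $\|w_Ja_J\|_s$, are $\lesssim_m\|w_JG\|_s$.

For $j\le J-m$, put $k=j+m$. Then \eqref{eq:cocycle} gives
\[
 e_j=H_ka_k-2^{k-J}H_ka_J+2^j\nabla S_{j-1}g_k .
\]
By Lemma~\ref{lem:kernel} and $w_j\le w_k\le w_J$, the last two terms again contribute $\lesssim_m\|w_JG\|_s$ to $\VV$.

For the first term, the fundamental theorem of calculus and $e_k=S_{k-1}e_k$ give $H_ka_k=(H_k1)a_k+H_k'e_k$. Here $H_k'$ has the kernel
\[
 h_k'(x,z)=\int_{\R^n}\int_0^1h_k(x,x')\,2^{-k}(x'-x)\,\varphi_{k-1}\big(x+\vartheta(x'-x)-z\big)\ud\vartheta\ud x' .
\]
It satisfies the bounds of Lemma~\ref{lem:kernel}, with $C$ replaced by a multiple of $\beta_k(x)$. We now observe that
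\begin{equation}\label{eq:gain}
 \frac{w_j(x)}{w_k(x)}\,\beta_k(x)\lesssim2^{-m}\qquad\text{for all }x .
\end{equation}
If $2^k>d(x)$, then $\beta_k(x)\le C_02^{-m}$ by \eqref{eq:small}. Otherwise $w_j/w_k\lesssim2^{-m(n+1)}$, and we use \eqref{eq:crude}.

By \eqref{eq:gain} and Lemma~\ref{lem:kernel}, $\rn{w_jH_k'e_k}{s}\lesssim2^{-m}\VV$. Since $|H_k1|\le\beta_k$, the bounds \eqref{eq:gain} and \eqref{eq:small} allow us to apply \eqref{eq:slope} with $c_k=c\,2^m(w_j/w_k)H_k1$, for a small constant $c$. Altogether,
\[
 \VV\le C2^{-m}\VV+C_m\|w_JG\|_s .
\]
Fix $m$ with $C2^{-m}\le1/2$. Then $\VV\lesssim\|w_JG\|_s$.

Finally, apply \eqref{eq:slope} with $c_k$ the indicator of the set where $k$ is the first index that maximizes $w_k\|a_k\|_X$. Letting $j_0\to-\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Fix $m$ as in Lemma~\ref{lem:tree}. For a dyadic cube $Q$, let $\lambda_Q=\inf_Q\MM_sG$.

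\emph{The stopping cubes.} Given $Q_0\in\triangle_J$, put
\begin{gather*}
 \mathscr T=\Big\{Q\subseteq Q_0:\sum_{Q\subseteq R\subseteq Q_0}\kappa_R\le4^{-m}\Big\},\\
 d(x)=\inf_{Q\in\mathscr T\cup\{Q_0\}}\big(\ell(Q)+\dist(x,Q)\big).
\end{gather*}
Suppose that $d(x)<2^k\le2^J$. Then there is a $Q\in\mathscr T$ with $\ell(Q)<2^k$ and $\dist(x,Q)<2^k$. We have $x\in3R$ for all its ancestors $R$ of side at least $2^k$. So \eqref{eq:small} holds, and Lemma~\ref{lem:tree} gives $\|\NN\|_s\lesssim\lambda_{Q_0}|Q_0|^{1/s}$. For a large constant $C$, the open set $O=\{\MM\NN>C\lambda_{Q_0}\}$ thus has measure at most $|Q_0|/2$.

The \emph{successors} of $Q_0$ are the maximal dyadic cubes $Q\subsetneq Q_0$ such that either $Q\subseteq O$, or the parent $\hat Q$ of $Q$ is not in $\mathscr T$. Let $\mathscr D(Q_0)$ be the set of dyadic subcubes of $Q_0$ that lie in no successor. If $\hat Q\notin\mathscr T$, then $\sum_{\hat Q\subseteq R\subseteq Q_0}\kappa_R>4^{-m}$, and all these $R$ belong to $\mathscr D(Q_0)$. Hence the successors satisfy
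\begin{equation}\label{eq:packing}
 \sum_Q|Q|\le\tfrac12|Q_0|+4^m\sum_{R\in\mathscr D(Q_0)}\kappa_R|R| .
\end{equation}

\emph{One generation.} Define $F_{Q_0}=y_J-y_k$ on each successor $Q\in\triangle_k$, and $F_{Q_0}=y_J$ on the rest of $Q_0$. Put $F_{Q_0}=0$ outside $Q_0$. We claim that
\begin{equation}\label{eq:F}
 \|F_{Q_0}\|_r\lesssim\lambda_{Q_0}|Q_0|^{1/r}.
\end{equation}
If $x\in Q_0$ lies in no successor, then $d(x)=0$ and $x\notin O$. For almost every such $x$,
\[
 \|y_J(x)\|=\lim_{j\to-\infty}\|S_jy_J(x)\|\le\NN(x)\le C\lambda_{Q_0}.
\]
Now let $Q\in\triangle_k$ be a successor. By maximality, $\hat Q\not\subseteq O$, and either $\hat Q=Q_0$ or the parent of $\hat Q$ lies in $\mathscr T$. So $d\le2^{k+2}$ on $Q$. The function $a=S_ky_J-2^{k-J}S_Jy_J$ therefore satisfies
\[
 \|a(z)\|\le2\NN(z)/w_k(z)\lesssim(1+2^{-k}\dist(z,Q))^{n+1}\NN(z).
\]
As $a=S_{k-1}a$, identity \eqref{eq:cocycle} reads
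\[
 y_J-y_k=\int\big[T_k^{-1}\varphi_{k-1}(\cdot-z)\big]a(z)\ud z .
\]
The bracket is a matrix function that does not involve $X$. Minkowski's inequality and the scalar bound \eqref{eq:off} in $L^r$ give
\begin{align*}
 \|y_J-y_k\|_{L^r(Q;X^N)}&\lesssim|Q|^{1/r}\int2^{-kn}(1+2^{-k}\dist(z,Q))^{-n-1}\NN(z)\ud z\\
 &\lesssim|Q|^{1/r}\inf_{\hat Q}\MM\NN\lesssim|Q|^{1/r}\lambda_{Q_0}.
\end{align*}
This proves \eqref{eq:F}.

\emph{Summation.} Fix $J$. Let $\mathscr F$ consist of the cubes in $\triangle_J$, their successors, the successors of these, and so on. The sets $\mathscr D(Q)$, $Q\in\mathscr F$, are disjoint. Sum \eqref{eq:packing} over finitely many generations below a cube $Q_0\in\mathscr F$, and absorb the terms with the factor $1/2$. By Proposition~\ref{prop:good}, this gives
\[
 \sum_{Q\in\mathscr F,\ Q\subseteq Q_0}|Q|\lesssim|Q_0| .
\]
So the indicator of $\mathscr F$ is a Carleson sequence, and almost every point lies in only finitely many cubes of $\mathscr F$. By telescoping, $y_J=\sum_{Q\in\mathscr F}F_Q$ almost everywhere. For $0\le h\in L^{p'}(\R^n)$, \eqref{eq:F} now yields
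\[
 \int\|y_J\|_X\,h\lesssim\sum_{Q\in\mathscr F}|Q|\inf_Q\MM_sG\,\inf_Q\MM_{r'}h\lesssim\int\MM_sG\,\MM_{r'}h\lesssim\|G\|_p\|h\|_{p'},
\]
because $s<p$ and $r'<p'$. Let $J\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hodge}]
Let $f\in L^p\otimes X$ and $y=Kf$. Since $By-f\in\kernel(D)$, we have $y_j=i(T_j^{-1}t_jD)f$. By Proposition~\ref{prop:apriori}, it suffices to prove that $\rn{S_{k-m}(T_k^{-1}t_kD)f}{p}\lesssim\|f\|_p$. By duality, this amounts to
\begin{equation}\label{eq:synth}
 \Big\|\sum_kb_k\Big\|_{p'}\lesssim\rn{h_k}{p'},\qquad b_k:=t_kD^*U_kS_{k-m}h_k ,
\end{equation}
for finite sequences $(h_k)$ in $L^{p'}\otimes X^*$. Here $U_k=(T_k^*)^{-1}$, which is local in $L^{p'}$.

We apply Proposition~\ref{prop:apriori} a second time, now to $(D^*,B^*,p',X^*)$ and the function $\sum_kb_k$. Denote the corresponding operators and integer by $\tilde T_j$ and $\tilde m$. The left side of \eqref{eq:synth} is then at most a constant times
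\[
 \sum_{l\in\Z}\rn{(b_{j,j+l})_j}{p'},\qquad b_{j,k}:=S_{j-\tilde m}(I-\tilde T_j^{-1}S_j)b_k .
\]
It remains to write $b_{j,k}$ as $2^{-|j-k|}$ times an $R$-bounded family applied to $h_k$.

Let $k<j$. Inserting smoothing operators that act as the identity, we get
\[
 b_{j,k}=2^{k-j}\big[S_{j-\tilde m}(I-\tilde T_j^{-1}S_j)S_{j-\tilde m-1}\big]\big[t_jD^*S_{j-\tilde m-2}\big]\big[S_{k-\tilde m-2}U_kS_{k-m}\big]h_k .
\]

Let $k\ge j$. Apply $t_kD^*$ to the equation $(\Lambda_k^*-it_kB^*D^*)U_kS_{k-m}h_k=S_{k-m}h_k$. This gives
\[
 it_kD^*B^*b_k=\Phi_kh_k,\qquad\Phi_k:=t_kD^*(S_kU_k-I)S_{k-m}.
\]
Since $\Phi_k=S_{j-m-1}\Phi_k$, we obtain
\[
 b_{j,k}=S_{j-\tilde m}\tilde T_j^{-1}\,it_jD^*B^*b_k=2^{j-k}\big[S_{j-\tilde m}\tilde T_j^{-1}S_{j-m-1}\big]\Phi_kh_k .
\]
By Lemma~\ref{lem:kernel}, the family $(\Phi_k)$ and all the bracketed families are $R$-bounded on $L^{p'}(X^*)$. This proves \eqref{eq:synth}, and completes the proof of Theorem~\ref{thm:main}.
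\end{proof}

\appendix

\section{The square root for $p<2$}\label{app}

We prove Corollary~\ref{cor:kato} for $p_-(L)<p<2$. We extrapolate from the case $p=2$ by the method of Blunck and Kunstmann \cite{BK} and Auscher \cite{Au}. The only new point is the following lemma.

\begin{lemma}\label{lem:nuclear}
Let $X$ be any Banach space, and let $U_t$ be one of $e^{-tL}$, $\sqrt t\,\nabla e^{-tL}$ and $tLe^{-tL}$. Then, for $X$-valued $f$ and every $M$,
\[
 \|1_EU_t1_Ff\|_2\lesssim_Mt^{-\frac n2(\frac1p-\frac12)}\big(1+\dist(E,F)/\sqrt t\big)^{-M}\|f\|_p .
\]
\end{lemma}

\begin{proof}
For scalar functions, the three families satisfy Gaussian $L^2$--$L^2$ off-diagonal bounds, and $e^{-tL}$ also satisfies $L^p$--$L^2$ bounds \cite{Au}. Rescale to $t=1$, put $\tau=1/(n+3)$, and consider the blocks $1_QU1_{Q'}$ of an operator $U$ for unit cubes $Q$ and $Q'$.

The blocks of $e^{-\tau L}$ map $L^2(Q')$ to $W^{1,2}(Q)$. So they belong to the Schatten class of exponent $n+1$, with norms decaying rapidly in $\dist(Q,Q')$. By H\"older's inequality, the blocks of $e^{-(n+1)\tau L}$ have rapidly decaying trace norms. Up to a constant, $U_1=U_\tau e^{-(n+1)\tau L}e^{-\tau L}$. Hence the blocks of $U_1$ are nuclear from $L^p(Q')$ to $L^2(Q)$, with rapidly decaying nuclear norms. The nuclear norm dominates the norm of the $X$-valued extension. Summing over the cubes by Young's inequality proves the lemma.
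\end{proof}

Let $X$ be a UMD space, and put $\mathcal T_0=\nabla L^{-1/2}$ and $\mathcal T_1=\sqrt L$. For $\sigma\in\{0,1\}$, we already know that $\|\mathcal T_\sigma u\|_2\eqsim\|\nabla^\sigma u\|_2$ for $X$-valued $u$. We show that
\begin{equation}\label{eq:weak}
 |\{\|\mathcal T_\sigma u\|>\alpha\}|\lesssim\alpha^{-p}\|\nabla^\sigma u\|_p^p,\qquad\nabla^\sigma u\in(L^p\cap L^2)\otimes X .
\end{equation}
The corollary then follows by Marcinkiewicz interpolation. For $\sigma=1$, we interpolate after composing with the projection onto gradient fields, which is bounded by the multiplier theorem.

Take a Calder\'on--Zygmund decomposition $u=g+\sum_ib_i$. Here $b_i$ is supported in a cube $Q_i$ of side $\varrho_i$, the cubes have bounded overlap, and
\[
 \|\nabla^\sigma g\|_2^2+\alpha^2\sum_i|Q_i|\lesssim\alpha^{2-p}\|\nabla^\sigma u\|_p^p,\qquad
 \|b_i\|_p\lesssim\varrho_i^\sigma\alpha|Q_i|^{1/p}.
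\]
For $\sigma=1$ this is the decomposition of Sobolev functions from \cite{Au}. Its proof uses only Whitney cubes and Poincar\'e's inequality, so it holds for $X$-valued functions; it is used in vector-valued form in \cite{HM}.

Let $\Psi_i=(I-e^{-\varrho_i^2L})^n$. Let $h_i$ be either $\nabla^\sigma(I-\Psi_i)b_i$ or $1_{\R^n\setminus4Q_i}\mathcal T_\sigma\Psi_ib_i$. Put $C_{i,1}=4Q_i$ and $C_{i,j}=2^{j+1}Q_i\setminus2^jQ_i$ for $j\ge2$. We claim that
\begin{equation}\label{eq:annuli}
 \|1_{C_{i,j}}h_i\|_2\lesssim2^{-jn}\alpha|Q_i|^{1/2}.
\end{equation}
In the first case this is immediate from Lemma~\ref{lem:nuclear}. In the second case we write
\[
 \mathcal T_\sigma\Psi_i=\int_0^\infty t^{-(1+\sigma)/2}U_t\,\phi(t)\ud t,\qquad
 \phi(t)=\frac1{\sqrt\pi}\sum_{k=0}^n(-1)^k\binom nk(t-k\varrho_i^2)_+^{-1/2},
\]
where $U_t=\sqrt t\,\nabla e^{-tL}$ if $\sigma=0$, and $U_t=tLe^{-tL}$ if $\sigma=1$. The function $\phi$ is locally integrable, and $|\phi(t)|\lesssim\varrho_i^{2n}t^{-n-1/2}$ for $t\ge(n+1)\varrho_i^2$. Lemma~\ref{lem:nuclear} with large $M$ and integration in $t$ give \eqref{eq:annuli}.

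By \eqref{eq:annuli}, $\int\|h_i\|F\lesssim\alpha|Q_i|\inf_{Q_i}\MM_2F$ for $0\le F\in L^2(\R^n)$. Kolmogorov's inequality then gives $\|\sum_ih_i\|_2^2\lesssim\alpha^2\sum_i|Q_i|$. Thus each of
\[
 \mathcal T_\sigma g,\qquad\mathcal T_\sigma\sum_i(I-\Psi_i)b_i,\qquad\sum_i1_{\R^n\setminus4Q_i}\mathcal T_\sigma\Psi_ib_i
\]
has squared $L^2$ norm $\lesssim\alpha^{2-p}\|\nabla^\sigma u\|_p^p$. Their sum equals $\mathcal T_\sigma u$ outside $\bigcup_i4Q_i$, so \eqref{eq:weak} follows from Chebyshev's inequality. \qed

\begin{thebibliography}{99}

\bibitem{Au} P.~Auscher, \emph{On necessary and sufficient conditions for $L^p$-estimates of Riesz transforms associated to elliptic operators on $\R^n$ and related estimates}, Mem. Amer. Math. Soc. 186 (2007), no.~871.

\bibitem{AAM} P.~Auscher, A.~Axelsson, A.~McIntosh, \emph{On a quadratic estimate related to the Kato conjecture and boundary value problems}, Contemp. Math. 505 (2010).

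\bibitem{AHLMT} P.~Auscher, S.~Hofmann, M.~Lacey, A.~McIntosh, Ph.~Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\R^n$}, Ann. of Math. 156 (2002).

\bibitem{AM} P.~Auscher, J.~M.~Martell, \emph{Weighted norm inequalities, off-diagonal estimates and elliptic operators, Part III}, J. Funct. Anal. 241 (2006).

\bibitem{AS} P.~Auscher, S.~Stahlhut, \emph{Remarks on functional calculus for perturbed first order Dirac operators}, Oper. Theory Adv. Appl. 240 (2014); numbering as in arXiv:1303.5047.

\bibitem{AL} M.~Avellaneda, F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{AKM} A.~Axelsson, S.~Keith, A.~McIntosh, \emph{Quadratic estimates and functional calculi of perturbed Dirac operators}, Invent. Math. 163 (2006).

\bibitem{BK} S.~Blunck, P.~Kunstmann, \emph{Calder\'on--Zygmund theory for non-integral operators and the $H^\infty$ functional calculus}, Rev. Mat. Iberoam. 19 (2003).

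\bibitem{DS} G.~David, S.~Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem{FMP} D.~Frey, A.~McIntosh, P.~Portal, \emph{Conical square function estimates and functional calculi for perturbed Hodge--Dirac operators in $L^p$}, J. Anal. Math. 134 (2018).

\bibitem{HK} T.~Hyt\"onen, M.~Kemppainen, \emph{On the relation of Carleson's embedding and the maximal theorem in the context of Banach space geometry}, Math. Scand. 109 (2011).

\bibitem{HM} T.~Hyt\"onen, A.~McIntosh, \emph{Stability in $p$ of the $H^\infty$-calculus of first-order systems in $L^p$}, Proc. Centre Math. Appl. Austral. Nat. Univ. 44 (2010); arXiv:1003.5456.

\bibitem{HMP1} T.~Hyt\"onen, A.~McIntosh, P.~Portal, \emph{Kato's square root problem in Banach spaces}, J. Funct. Anal. 254 (2008); numbering as in arXiv:math/0703012.

\bibitem{HMP2} T.~Hyt\"onen, A.~McIntosh, P.~Portal, \emph{Holomorphic functional calculus of Hodge--Dirac operators in $L^p$}, J. Evol. Equ. 11 (2011); arXiv:0907.2274.

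\bibitem{HNP} T.~Hyt\"onen, J.~van Neerven, P.~Portal, \emph{Conical square function estimates in UMD Banach spaces and applications to $H^\infty$-functional calculi}, J. Anal. Math. 106 (2008).

\bibitem{HNVW} T.~Hyt\"onen, J.~van Neerven, M.~Veraar, L.~Weis, \emph{Analysis in Banach spaces}, Vols. I--III, Springer, 2016--2023.

\bibitem{KMM} N.~Kalton, S.~Mayboroda, M.~Mitrea, \emph{Interpolation of Hardy--Sobolev--Besov--Triebel--Lizorkin spaces and applications to problems in partial differential equations}, Contemp. Math. 445 (2007).

\bibitem{Le} A.~Lerner, \emph{A simple proof of the $A_2$ conjecture}, Int. Math. Res. Not. (2013).

\bibitem{LL} A.~Lewko, M.~Lewko, \emph{Estimates for the square variation of partial sums of Fourier series and their rearrangements}, J. Funct. Anal. 262 (2012).

\bibitem{MP} A.~M{\aa}lqvist, D.~Peterseim, \emph{Localization of elliptic multiscale problems}, Math. Comp. 83 (2014).

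\bibitem{MT} F.~Murat, L.~Tartar, \emph{$H$-convergence}, in: Topics in the mathematical modelling of composite materials, Birkh\"auser, 1997.

\bibitem{PX} G.~Pisier, Q.~Xu, \emph{The strong $p$-variation of martingales and orthogonal series}, Probab. Theory Related Fields 77 (1988).

\end{thebibliography}

\end{document}
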